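\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Collisions in chemotaxis]{Collisions of bubbles and stability of blowup\\ in the doubly parabolic Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the doubly parabolic Keller--Segel system in two dimensions are shown to concentrate any multiple of $8\pi$ at one point in finite time. In a disc, an $N$-symmetric solution with a singularity of mass $8\pi N$ exists for every $N\ge2$. A singularity of mass $16\pi$ occurs in every smooth bounded domain, with no symmetry. The proof is topological. It rests on a second result: a blowup with an interior point of mass $8\pi$ is stable under all small perturbations of the data.
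\end{abstract}

\maketitle

\section{Introduction}

Our subject is the doubly parabolic Keller--Segel model of chemotaxis
\begin{align}
u_t-\Delta u+\nabla\cdot(u\nabla v)&=0,\label{equ}\\
\tau v_t-\Delta v+v&=u,\label{eqv}
\end{align}
in a smooth bounded connected domain $\Omega\subset\R^2$, with an arbitrary $\tau>0$ and with
\begin{equation}\label{ini}
\partial_\nu u=\partial_\nu v=0\ \text{ on }\partial\Omega,\qquad u(0)=u_0\ge0,\quad v(0)=v_0\ge0 .
\end{equation}
For $0\not\equiv u_0\in C(\overline\Omega)$ and $v_0\in W^{1,\infty}(\Omega)$ there is a unique classical solution on a maximal interval $[0,T)$. It is positive for $t>0$, conserves the mass $M=\int u_0$, and depends continuously on the data on compact time intervals. If $T<\infty$, then $u$ is unbounded. In that case, as we check in Section \ref{s2}, the blowup set $S$ is finite and
\begin{equation}\label{mu}
u(t)\rightharpoonup\mu=f\dd x+\sum_{x\in S}m(x)\delta_x\qquad\text{as }t\to T.
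\end{equation}
The natural unit for $m(x)$ is the mass $8\pi$ of the \emph{bubbles}
\[
U_{\la,\xi}(x)=8\la^2\big(\la^2+|x-\xi|^2\big)^{-2}.
\]
We call $x\in S\cap\Omega$ \emph{simple} if $m(x)=8\pi$. The question studied here is whether all interior blowup points are simple.

For the parabolic-elliptic model ($\tau=0$) this question has a long history, see \cite{S,CLW}. Biler, Karch and Zienkiewicz \cite{BKZ} proved that $N$-symmetric solutions, i.e.\ those invariant under the rotation by $2\pi/N$, concentrate exactly $8\pi$ when $M/N$ is small. On the other hand, a collision of two bubbles, with mass $16\pi$, was predicted in \cite{SSV} and constructed by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN2}.

Much less is available for $\tau>0$. The inequality $m(x)\ge8\pi$ at isolated interior blowup points is due to Nagai, Senba and Suzuki \cite{NSS}. Radial solutions with a simple blowup point were constructed by Herrero and Vel\'azquez \cite{HV}, and by Schweyer \cite{Sch} together with their stability in the radial class. Whether that mechanism is typical is described as widely open in \cite{HW}. We know of no earlier example with $m(x)>8\pi$.

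\begin{theorem}[Blowup with $8\pi N$ concentration of mass]\label{coll}
Let $\tau>0$.

{\rm(i)} Let $\Omega$ be a disc centered at $0$, $N\ge2$, and $8\pi N<M<8\pi(N+1)$. There exist smooth positive $N$-symmetric data of mass $M$ such that
\[
T<\infty,\qquad S=\{0\},\qquad m(0)=8\pi N .
\]

{\rm(ii)} Let $\Omega$ be arbitrary, $\omega\subset\Omega$ open and nonempty, and $16\pi<M<24\pi$. There exist smooth positive data of mass $M$ such that $T<\infty$, $S=\{x_0\}\subset\omega$, and $m(x_0)=16\pi$.
\end{theorem}

\begin{remark}
The condition $M>8\pi N$ in (i) is optimal. If an $N$-symmetric solution with $M\le8\pi N$ blows up at the origin, then $m(0)=8\pi$, by Proposition \ref{quant} and because $f>0$. This is the counterpart for $\tau>0$ of the theorem in \cite{BKZ}, with the exact threshold for $M/N$.
\end{remark}

\begin{remark}
By Proposition \ref{quant}, along a sequence $t_n\to T$ these singularities consist of $N$ (resp.\ two) separated bubbles at mutual distances $o(\sqrt{T-t_n})$. Hence the mechanism differs from that in \cite{CGMN2}, where the distance is asymptotic to $4\sqrt{T-t}$. We do not determine the rates.
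\end{remark}

The solutions in Theorem \ref{coll} are found as thresholds between different patterns of simple blowup. For $\tau=0$, such a threshold role of the $16\pi$ collision is conjectured in \cite{CGMN2}. To turn this picture into a proof, we need the following result, which assumes neither symmetry nor a blowup rate.

\begin{theorem}[Stability of simple blowup]\label{stab}
Suppose that the solution with the data $(u_0,v_0)$ blows up at $T<\infty$ and has at least one simple blowup point. If nonnegative data $(u_0^n,v_0^n)$ tend to $(u_0,v_0)$ in $C(\overline\Omega)\times W^{1,\infty}(\Omega)$, then the corresponding solutions blow up for large $n$, and $T_n\to T$, $\mu_n\rightharpoonup\mu$.
\end{theorem}

\begin{corollary}\label{open}
The data leading to a finite time blowup at exactly one point, which is simple, form an open set. In a disc, this set contains all radial data with $T<\infty$. In particular, the blowup of the Herrero--Vel\'azquez solutions persists under nonradial perturbations.
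\end{corollary}

For $\tau=0$, the nonradial stability of a particular blowup solution was proved in \cite{CGMN1}. The continuity of the blowup time was combined with a topological argument by Merle \cite{Me} for the nonlinear heat equation.

Sections \ref{s2} and \ref{s3} are preparatory. The idea of bounding the free energy by its dissipation comes from Winkler's work \cite{W2} on radial solutions. The backward rescaling follows \cite{S}, and the selection of bubbles follows \cite{BM,LS}. The heart of the paper is Section \ref{s4}, where we show that a collapsed bubble cannot reopen. There, the local moment method of \cite{BKZ} is used with a Gaussian weight, in the spirit of Wei's monotonicity formula for $\tau=0$ \cite{We}. The new point is that the contribution of $\tau v_t$ is a time derivative, up to an error superlinear in the local dissipation. If nearby solutions survive past $T$, this forces $f$ to vanish at the blowup point at a power rate, which positivity forbids. Theorem \ref{coll} is proved in Section \ref{s5}.

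\subsection*{Notations}
$B_r(x)$ is a disc, $B_r=B_r(0)$, and $E=-\frac1{2\pi}\log|x|$. We write
\[
w=\log u-v,\qquad g=\Delta v+u,\qquad e=u|\nabla w|^2+\tau v_t^2 .
\]
For solutions, $u_t=\nabla\cdot(u\nabla w)$ and $g=\tau v_t+v$, and the free energy $F=\int uw+\frac12\|v\|_{H^1}^2$ satisfies $F'=-\int e$. The number $\|\sqrt u\,\nabla w\|_2+\|g\|_2$ is called the \emph{defect} of a pair $(u,v)$. The rescaling by $r$ replaces $(u,v)$ with $(r^2u,v)(x_0+rx,t_0+r^2t)$. It preserves the mass and $\iint e$, and multiplies the defect by $r$. Weak convergence of measures on $\R^2$ is tested on compactly supported functions. Subsequences are not relabeled.

\section{Uniform estimates up to the blowup time}\label{s2}

Fix $K\ge1$. In this section the data are $C^2$, satisfy the boundary conditions, and
\begin{equation}\label{class}
u_0\ge1/K,\qquad\|u_0\|_1+\|(1-\Delta)v_0\|_1\le K,\qquad F(0)\le K .
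\end{equation}
The solution is considered on an interval $[0,T)$ with $T\le K$, not necessarily maximal. Constants depend on $K,\Omega,\tau$ only. After a small shift of time, any solution satisfies \eqref{class}, with $K$ locally uniform in the data.

Setting $u(t)=(1-\Delta)v_0$ for $t<0$, we have
\begin{equation}\label{duh}
v(t)=\int_0^\infty{\rm e}^{s(\Delta-1)}u(t-\tau s)\dd s .
\end{equation}
The $L^p$--$L^q$ estimates of the Neumann heat semigroup \cite[Lemma 1.3]{W1} give, for all probability densities $\rho$ and all discs,
\begin{equation}\label{lin}
\|v\|_4\le C,\qquad\int\rho v\le C\log(2+\|\rho\|_2),\qquad\int_{\Omega\cap B_r(x)}|\nabla v|\le Cr .
\end{equation}
Indeed, for $s\le1$ the integrand of \eqref{duh} contributes at most a multiple of $s^{-3/4}$, of $\min(s^{-1},s^{-1/2}\|\rho\|_2)$, and of $\min(s^{-1/2},r^2s^{-3/2})$, respectively. The last bound in \eqref{lin} is scale invariant, and so is
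\begin{equation}\label{move}
\Big|\frac{\rm d}{{\rm d}t}\int\varphi u\Big|\le\Big(\int u|\nabla\varphi|^2\Big)^{1/2}\Big(\int_{{\rm supp}\,\varphi}e\Big)^{1/2}.
\end{equation}
Define
\[
D(t)=\frac{2K}T+\int_\Omega e,\qquad H(t)=\int_0^tD,\qquad\Lambda(t)=\sup_{0<h\le t}\frac1h\int_{t-h}^tD\ \ge D(t)\ge2 .
\]

\subsection{Lower bounds of the density}

\begin{lemma}\label{pos}
{\rm(i)} $u(x,t)\ge\Lambda(t)^{-C}$ for $T/2\le t<T$.

{\rm(ii)} If $\int_0^TD<\infty$ and $x_0\in\Omega$, then for some $C'$, all $t<T$ and small $r$,
\[
\int_{\{r<|x-x_0|<2r\}}u(t)\ge r^2\exp\big(-C'\sqrt{|\log r|}\big).
\]
\end{lemma}

\begin{proof}
Let $L=\log u$, so that $L_t=\Delta L+|\nabla L|^2-\nabla v\cdot\nabla L-\Delta v$. For $\kappa={\rm e}^{t/\tau}$ and $z={\rm e}^{-pL-\kappa v}$, integration by parts gives
\[
\frac{\rm d}{{\rm d}t}\int z\le-\int z\Big[p(1+p)|\nabla L|^2+p\big(\kappa+\tfrac\kappa\tau-1-p\big)\nabla L\cdot\nabla v+\kappa\big(\tfrac\kappa\tau-p\big)|\nabla v|^2\Big].
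\]
The quadratic form is positive for a small $p>0$, so $\int z\le C$. By Jensen's inequality $\int\rho\log z\le2\log(C\|\rho\|_2)$, and \eqref{lin} yields
\begin{equation}\label{avL}
\int\rho L\ge-C\log(2+\|\rho\|_2).
\end{equation}

Fix $t$, and solve the Neumann problem $\rho_\sigma=\Delta\rho+\nabla\cdot(\rho\nabla v(t-\sigma))$, starting from a smooth probability density $\rho_0$ with compact support in $\Omega$. Let $y=\|\rho\|_2^2$. Since $\Delta v\le g$ and $\|g\|_2^2\le CD$, the inequalities of Ladyzhenskaya and Nash give
\[
y'\le-2\|\nabla\rho\|_2^2+\int\rho^2|g|\le-cy^2+CD(t-\sigma)y .
\]
Moreover,
\[
\frac{\rm d}{{\rm d}\sigma}\int\rho L(t-\sigma)=\int\rho(\Delta v-|\nabla L|^2)\le C\big(yD(t-\sigma)\big)^{1/2}.
\]
For $\sigma\le h=1/\Lambda(t)\le T/2$ the first inequality implies $y\le C/\sigma$. The integral of the last expression over $[\sigma/2,\sigma]$ is then at most $C(\sigma\Lambda)^{1/2}$. Summing over dyadic $\sigma$ and using \eqref{avL} at the time $t-h$, we get $\int\rho_0L(t)\ge-C\log\Lambda$. This is (i).

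In (ii), take $\rho_0\le Cr^{-2}$ supported in the annulus. Now $y\le C'/(r^2+\sigma)$ for all $\sigma\le t$. The Cauchy--Schwarz inequality gives $\int\rho_0L(t)\ge-C'\sqrt{|\log r|}$, and Jensen's inequality concludes the proof.
\end{proof}

\subsection{A logarithmic bound of the free energy}

Let $B$ be a disc, $V=E*(u\un_B)$ and $J=\nabla u-u\nabla V$. For a Lipschitz vector field $\Phi$ vanishing outside $B$, symmetrization gives
\begin{equation}\label{vir}
\frac1{4\pi}\iint_{B\times B}k_\Phi(x,y)\,u(x)u(y)-\int u\,\nabla\cdot\Phi=\int\Phi\cdot J,
\end{equation}
where $k_\Phi(x,y)=(\Phi(x)-\Phi(y))\cdot(x-y)/|x-y|^2$. The function $h=v-V$ satisfies $\Delta h=g$ in $B$, and $J=u\nabla w+u\nabla h$.

\begin{lemma}\label{expV}
Let $u>0$ be Lipschitz on $B=B_1$, $\int u\le2K$, and $v\in H^2(B)$. If the defect and $\|\nabla v\|_2$ are at most $A$, $A\ge2$, then $\int_{B_{1/2}}{\rm e}^{V/2}\le A^C$.
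\end{lemma}

\begin{proof}
Testing $u=g-\Delta v$ shows that $\int_{B_{3/4}}u|\psi|\le CA\|\psi\|_{H^1(B_{7/8})}$. Since $\|\nabla h\|_{H^1(B_{7/8})}\le CA$, it follows that $\|J\|_{L^1(B_{3/4})}\le CA^2$. By duality, it also follows that $I(z)=\int_{B_{3/4}}u(y)|y-z|^{-1}\dd y$ satisfies $\|I\|_{L^2(B_{1/2})}\le CA$.

Fix $z\in B_{1/2}$. Let $m(r)$ be the mass in $B_r(z)$, and let $0<a<b\le\rho=A^{-2}$. Use \eqref{vir} with $\Phi=(x-z)\ell(|x-z|)$, $\ell(s)=\log_+(b/\max(s,a))$. Since $s\log(s'/s)\le s'-s$, the kernel $k_\Phi$ differs from $\ell(\max(|x-z|,|y-z|))$ by at most $1$. Hence
\[
\Big|\int_a^bm(m-8\pi)\frac{{\rm d}r}r\Big|\le C .
\]
Let $\la$ be the largest $r\le\rho$ with $m(r)\le4\pi$. As $m$ is monotone, both $\int_0^\la m\dd r/r$ and $\int_0^\rho(m-8\pi)_+\dd r/r$ are bounded. Therefore
\[
2\pi V(z)\le\int_0^1m\frac{{\rm d}r}r\le8\pi\log\frac\rho\la+C\log A .
\]
If $\la<\rho$, then $4\pi/\la\le I(z)$. Thus ${\rm e}^{V/2}\le A^C(1+I^2)$.
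\end{proof}

\begin{proposition}\label{unif}
For $0\le t<T$,
\[
H(t)\le C\log\frac{2K}{T-t},\qquad\int_t^T\!\sqrt D\le C(T-t)^{1/3},\qquad F(0)\ge-C\log\frac{2K}T .
\]
\end{proposition}

\begin{proof}
Let $t\ge T/2$. By Lemma \ref{pos}(i), $\|\nabla w\|_2^2\le D/\min u\le\Lambda^C$ and $|\int w|\le C\log\Lambda$. So $\|w\|_{H^1}\le\Lambda^C$. From $F\le K$ and $\int uw=\int(\nabla v\cdot\nabla w+gw)$ we obtain $\|v\|_{H^1}\le\Lambda^C$.

Let $W=(1-\Delta)^{-1}u$ with the Neumann condition, so that $\|W\|_2\le C$. Cover $\overline\Omega$ by the images of the half-size parts of finitely many conformal charts $\phi$. Each is defined on the unit disc, or on the upper half-disc with the diameter mapped into $\partial\Omega$, and is smooth up to the boundary. The pair $(|\phi'|^2u\circ\phi,\,v\circ\phi)$, reflected evenly in the second case, satisfies the assumptions of Lemma \ref{expV} with $A=\Lambda^C$. The function $W\circ\phi-V$ and its Laplacian are bounded in $L^2(B_1)$, so this function is bounded on $B_{1/2}$. Hence $\int_\Omega{\rm e}^{W/2}\le\Lambda^C$. By Jensen's inequality,
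\begin{equation}\label{loj}
F=\int u\big(\log u-\tfrac12W\big)+\tfrac12\|v-W\|_{H^1}^2\ge M\log\frac M{\int{\rm e}^{W/2}}\ge-C\log\Lambda .
\end{equation}
Consequently $\Lambda\ge{\rm e}^{cH}$ on $[T/2,T)$. By the weak type maximal inequality, the set of $t\ge T/2$ with $k\le H(t)<k+1$ has measure at most $C(k+1){\rm e}^{-ck}$. Summation over $k$ gives the first estimate. The second one follows on dyadic intervals. Finally, $\Lambda(t)\le CH(3T/4)/T$ for some $t\in[T/2,3T/4]$, and \eqref{loj} gives the third one.
\end{proof}

\subsection{The measure at the blowup time}

\begin{lemma}\label{eps}
There is $\e_0>0$ with the following property. If $r^2\le t_0<T$, and the mass in $\Omega\cap B_r(x_0)$ is at most $\e_0$ for $t_0-r^2\le t\le t_0$, then $Q:=\sqrt u+|\nabla v|\le C/r$ at $(x_0,t_0)$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\e_0=1/n$ and $C=n$. In each closed cylinder, maximize the product of $Q$ and $r-\max(|x-x_0|,\sqrt{t_0-t})$. Rescale by $\la_n=1/Q\to0$ at the maximum point. We obtain solutions with $Q(0,0)=1$ and $Q\le2$ on backward cylinders of radius $n/2$. By \eqref{lin} and the gradient bound, the term $\la_n^2v$ in the rescaled equation \eqref{eqv} tends to zero locally uniformly. By parabolic estimates, $u$ and $\nabla v$ converge locally uniformly, on a plane or a closed half-plane. In the limit $u=0$, and $v$ solves the heat equation with the Neumann condition. After reflection, $\nabla v$ is a bounded ancient caloric function. So it is a constant unit vector, contrary to the last bound in \eqref{lin}.
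\end{proof}

Let $T$ be the blowup time. By \eqref{move} and Proposition \ref{unif}, $u(t)$ has a weak limit $\mu$, and
\begin{equation}\label{mod}
\Big|\int\varphi u(t)-\int\varphi\dd\mu\Big|\le C(T-t)^{1/3}\|\nabla\varphi\|_\infty .
\end{equation}
By Lemma \ref{eps}, $u$ and $\nabla v$ stay bounded near each $x$ with $\mu(\{x\})<\e_0$. This proves \eqref{mu}, with $S$ finite and nonempty, and $m(x)\ge\e_0$. Nonnegative weak solutions of $u_t=\nabla\cdot(\nabla u-ub)$ with bounded $b$ satisfy H\"older estimates and the Harnack inequality \cite{AS}. Hence $u(t)\to f>0$ locally uniformly in $\Omega\setminus S$.

\section{Bubbles at an interior blowup point}\label{s3}

\subsection{Almost stationary sequences}
In the next two lemmas, the pairs $(u_n,v_n)$ are smooth on discs exhausting $\R^2$, with $u_n>0$. They have bounded masses and defects, satisfy the last bound of \eqref{lin} uniformly, and $u_n\rightharpoonup\nu$.

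There is $\e_1>0$ such that, for $r\le1$,
\begin{equation}\label{small}
\int_{B_{2r}(x)}u_n\le\e_1\quad\Longrightarrow\quad\int_{B_r(x)}\big(u_n^2+|\nabla\sqrt{u_n}|^2\big)\le Cr^{-2}.
\end{equation}
Indeed, for a cutoff function $\zeta$, the integral $I=\int\zeta^2|\nabla u|^2/u$ equals
\[
\int\zeta^2\big(\nabla u\cdot\nabla w+u(u-g)\big)-2\int\zeta(\nabla u-u\nabla w)\cdot\nabla\zeta\le\frac I2+2\int\zeta^2u^2+\frac C{r^2},
\]
while $\int\zeta^2u^2\le C\|\nabla(\zeta u)\|_1^2\le C\e_1(I+r^{-2})$.

\begin{lemma}\label{alt}
Each atom of $\nu$ contains a bubble: there are $\xi_n$ tending to the atom and $\la_n\to0$ such that $u_n$, rescaled by $\la_n$ at $\xi_n$, tends to $U_{1,0}$ in $L^1_{\rm loc}$. If the defects tend to zero, then either $\nu$ is a bubble and the convergence holds in $L^1_{\rm loc}$, or $\nu$ is a finite (possibly empty) sum of atoms.
\end{lemma}

\begin{proof}
Assume first that the defects tend to zero. Let $\Sigma$ be the set of atoms of mass at least $\e_1$. Off $\Sigma$, \eqref{small} shows that $u_n$ converges in each $L^p_{\rm loc}$, $p<\infty$, and that $v_n$ is bounded in $H^2_{\rm loc}$ up to constants. The limits satisfy $-\Delta v=\nu$ in $\R^2$, and $\nabla u=u\nabla v$ off $\Sigma$. So $u=c\,{\rm e}^v$ with a constant $c\ge0$. If $\Sigma=\emptyset$ and $c>0$, then $u$ is a bubble, because finite mass solutions of $-\Delta\log u=u$ in $\R^2$ are bubbles \cite{CL}.

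In general, let $B_{\la_n}(\xi_n)$ be a smallest disc of mass $\e_1/2$ centered near a given atom. Rescaled to this disc, the sequence has vanishing defects, $\Sigma=\emptyset$ and a nonzero limit. This limit is a bubble, which proves the first claim after an adjustment of $\la_n,\xi_n$. In particular, atoms have mass at least $8\pi$. So in the first paragraph ${\rm e}^v$ is not integrable near an atom, and $\Sigma\ne\emptyset$ forces $c=0$.
\end{proof}

\begin{lemma}\label{tree}
If $\nu=m\delta_0$, then $m=8\pi k$, and along a subsequence
\[
u_n-\sum_{i=1}^kU_{\la_n^i,\xi_n^i}\to0\ \text{ in }L^1_{\rm loc},\qquad\la_n^i+|\xi_n^i|\to0,\qquad\frac{\la_n^i}{|\xi_n^i-\xi_n^j|}\to0\quad(i\ne j).
\]
\end{lemma}

\begin{proof}
We omit $n$. A bubble has no atoms. So two sequences $(\la,\xi)$ as in Lemma \ref{alt} are, along a subsequence, either asymptotically equal or separated as in the statement. Choose a separated family of the largest size $k$ over all subsequences. Then each atom of each rescaled limit is a limit of rescaled centers $\xi^j$.

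Let $\la^i\ll r\le1$. The limit at the scale $r$ around $\xi^i$ has an atom, so it is purely atomic, by Lemma \ref{alt} or by the assumption. Therefore, for each fixed $A$,
\begin{equation}\label{vac}
\text{the mass of }\{|x-\xi^i|\le Ar,\ \min\nolimits_j|x-\xi^j|\ge r/A\}\text{ tends to }0 .
\end{equation}
Arrange the numbers $\la^i$, $|\xi^i-\xi^j|$, $1$ in classes of comparable size $a_0\ll\dots\ll a_p$, and let $A\to\infty$ slowly. The points of a fixed disc whose nearest center is $\xi^i$ lie in $B_{A\la^i}(\xi^i)$, in the sets \eqref{vac} with $r=a_1,\dots,a_p$, or in the necks $\{\alpha\le|x-\xi^i|\le\beta\}$ with $\alpha=Aa_l$, $\beta=a_{l+1}/A$. It remains to show that the mass $P$ of a neck tends to zero.

Put $\xi^i=0$. By \eqref{vac}, the largest mass $\eta$ of an annulus $\{r<|x|<2r\}$ with $\alpha/16\le r\le16\beta$ tends to zero. Use \eqref{vir} in $B_1$ with $\Phi=x\chi(|x|)$, where $\chi=1$ on $[\alpha,\beta]$, ${\rm supp}\,\chi\subset[\alpha/2,2\beta]$, and $|s\chi'(s)|\le C$. The gradient $\nabla h$ is bounded in $L^4(B_{1/2})$. Hence \eqref{small} on dyadic annuli bounds the right-hand side by $C\beta^{1/2}$.

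The kernel $k_\Phi$ is bounded. For $x$ in the neck, it equals $1$ if $y$ is in the neck, it is at least $8/9$ if $|y|<\alpha/8$, and it is $O(|x|/\beta)$ if $|y|>8\beta$. Since $B_{\alpha/8}$ carries mass at least $8\pi-o(1)$, the left-hand side is at least $(\frac{32}9-2-o(1))P-C\eta$. Thus $P\to0$.
\end{proof}

\subsection{The parabolic scale}
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We will twice use the functions
\begin{equation}\label{psi}
\psi_\e(x)=x_l\,\chi(\log|x|/\log\e),\quad l=1,2 .
\end{equation}
They equal $x_l$ near $0$, vanish outside $B_\e$, and $\|\psi_\e\|_{H^2}\to0$ as $\e\to0$.

\begin{proposition}\label{quant}
If $x_0\in S\cap\Omega$, then $m(x_0)=8\pi k$ with $k\in\mathbb N$. Along a sequence $t_n\to T$, the function $u(t_n)-f$ is, up to $o(1)$ in $L^1$ near $x_0$, a sum of $k$ separated bubbles with $\la_n^i+|\xi_n^i-x_0|=o(\sqrt{T-t_n})$. If the solution is $N$-symmetric about $x_0$, then $k=1$ or $k\ge N$.
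\end{proposition}

\begin{proof}
Let $d_j$ be the integral of $D$ over $\{4^{-j-1}T\le T-t\le4^{-j}T\}$. By Proposition \ref{unif}, the numbers $\sum_{i\ge0}2^{-i}d_{j+i}$ have bounded Ces\`aro means, so they are bounded along some $j_n\to\infty$. Rescale at $(x_0,T)$ by $2^{-j_n}\sqrt T$. Then $\int_{-1}^0|s|^{1/2}\int e_n\dd x\dd s\le C$. By \eqref{move}, the functions $\int\varphi u_n(s)$ are H\"older continuous on $[-1,0]$, with the exponent $1/4$ and the constant $C\|\nabla\varphi\|_\infty$. Hence $u_n(s)\rightharpoonup\nu_s$ uniformly in $s$, where $\nu_0=m\delta_0$, $m=m(x_0)$. Wide test functions show that $\nu_s(\R^2)=m$.

By Lemma \ref{eps}, the set of $(y,s)\in\R^2\times(-1,0]$ with $\nu_s(\{y\})<\e_0$ is relatively open. On this set $\nu_s$ has a continuous density, solving a drift-diffusion equation with a locally bounded drift. By the Harnack inequality, each zero of the density is the top of a backward cylinder of zeros. The time slices of the set are connected. So the times at which the density vanishes identically form a closed set, which contains $0$ and a left neighborhood of each of its points. Thus every $\nu_s$ is a sum of atoms of mass at least $\e_0$.

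These atoms do not move. Indeed, a weak limit $q\in L^2_{\rm loc}(\R^2\times(-1,0))$ of $\partial_sv_n$ satisfies, by \eqref{eqv},
\[
\iint\varphi_s\dd\nu_s\dd s=\iint q\,(\tau\varphi_s+\Delta\varphi).
\]
The set of $s\in(-1,0)$ where the number of atoms is maximal is open. There, by \eqref{move}, the mass $m_i$ and the position $\xi_i$ of each atom are locally $H^1$ functions. Taking $\varphi=\eta(s)\psi_\e(y-\xi_i(s))$ and $\e\to0$, we get $\int m_i\eta\,\xi_i'=0$ for each test function $\eta$. So the positions are locally constant. By the continuity of $\nu_s$, that set of times is also closed. It follows that $\nu_s=m\delta_0$ for all $s$.

Now apply Lemma \ref{tree} at times $s_n\in[-\frac12,-\frac14]$ with bounded defects. Outside the parabolic disc, $u(t_n)\to f$ pointwise near $x_0$ and the masses converge, so the convergence holds in $L^1$. In the symmetric case, the rotations permute the bubbles asymptotically. At most one bubble has $|\xi_n^i-x_0|/\la_n^i$ bounded, and any other has $N$ separated images.
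\end{proof}

\section{Proof of stability of simple blowup}\label{s4}

\subsection{Functions close to a bubble}
Let $\F(u)=\int u\log u-\frac12\int u\,E*u$. All bubbles have the same value $\F_*$ of this functional. We write $\jap x=\max(\la,|x-\xi|)$.

\begin{lemma}\label{near}
Let $B=B_1(\xi)$, $\la\le1/4$, $0<\e\le1/2$. Let $u$ be smooth and positive on $\overline B$, zero elsewhere, and $u\le A\jap x^{-2}$. Let $\|u-U_{\la,\xi}\|_1\le\delta$, where $\delta$ is sufficiently small in terms of $A$ and $\e$. Define $J$ as in \eqref{vir}. Then, with $C=C(A,\e)$:

{\rm(i)} some bubble $U'$ satisfies $\|u-U'\|_1\le C\alpha$, where $\alpha=\int_B\jap x|J|+\la^{2-\e}$;

{\rm(ii)} if $\int_{B_s(\xi)}\jap x|J|\le As^{1/2}$ for $\la\le s\le1$, then $|\F(u)-\F_*|\le C\delta\log^2\delta$.
\end{lemma}

\begin{proof}
Put $\xi=0$, and let $m(s)$ be the mass in $B_s$. By the pointwise bound, the kernel $\ell(x,y)=\log(\max(\jap x,\jap y)/|x-y|)$ satisfies $\sup_x\int|\ell(x,y)|u(y)\dd y\le C$. So ${\rm e}^V$ is comparable to $\gamma(\jap x)$, where
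\[
\gamma(s)=\exp\Big(-\frac1{2\pi}\int\log\max(s,\jap y)\,u(y)\dd y\Big).
\]
Since $s\gamma'/\gamma=-m(s)/2\pi$, we have $\gamma(s')\le C(s/s')^{4-\e}\gamma(s)$ for $\la\le s\le s'$.

Let $z=u{\rm e}^{-V}$, so that $\nabla z={\rm e}^{-V}J$, and let $c$ be the mean of $z$ over $B_\la$. The Poincar\'e inequality on dyadic discs gives $\int_{B_s}|z-c|\le Cs^2\int_{B_s}|\nabla z|/\jap x$. We multiply this by $\gamma(s)$ and sum over dyadic radii to get, for $\la\le s\le1$,
\begin{equation}\label{gibbs}
\int_{B_s}|u-c\,{\rm e}^V|\le C\int_{B_s}\jap x|J|,\qquad c\,{\rm e}^V\le C\la^{2-\e}\jap x^{\e-4}.
\end{equation}
For $\la\le s\le1/2$, identity \eqref{vir} with $\Phi=x$ in $B_s$ and $\Phi=0$ outside $B_{2s}$ gives
\begin{equation}\label{poh}
|m(s)-8\pi|\le C\int_{B_{2s}}\jap x|J|+C\int_{\{|y|>s\}}\frac s{|y|}\,u .
\end{equation}
In particular, $\|u-c\,{\rm e}^V\|_{L^1(\R^2)}+|m(1)-8\pi|\le C\alpha$.

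(i) We may assume that $\alpha$ is small. Let $U'$ minimize $\delta'=\|u-U'\|_1$ among bubbles, and write $c\,{\rm e}^V=U'{\rm e}^\phi$. By the stereographic projection, $\frac12U'\dd x$ is the area element of the unit sphere. On the sphere, $-\Delta\phi$ is the measure $(u-U')\dd x-(m(1)-8\pi)\delta_\infty$, whose norm is at most $2\delta'$. The Green formula and Jensen's inequality give $\|\phi-\bar\phi\|_4\le C\delta'$ and $\int{\rm e}^{4|\phi-\bar\phi|}\le C$. A comparison of masses then bounds the mean $\bar\phi$ by $C(\alpha+\delta')$. Therefore
\[
\|u-U'-U'\phi\|_1\le C(\alpha+\delta'^2),
\]
and $(\Delta+2)\phi$ is a measure of norm at most $C(\alpha+\delta'^2)$. So, up to an error of that size in $L^1$, $\phi$ is a first spherical harmonic $\phi_1$. The functions $U'\phi_1$ form the tangent space to the family of bubbles. Hence another bubble lies within $C(\alpha+\delta'^2)$ of $u$. By minimality, $\delta'\le C\alpha$.

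(ii) We have
\[
\F(u)=\int u\log(\jap x^2u)+\int_\la^1\Big(2m-\frac{m^2}{4\pi}\Big)\frac{{\rm d}s}s-\frac1{4\pi}\iint\ell(x,y)u(x)u(y).
\]
Compare this with the same formula for $U_{\la,0}\un_B$, whose energy is $\F_*+O(\la^2|\log\la|)$; here $\la^2\le C\delta$. The last terms differ by $O(\delta)$. Put $\delta_s=\min(\delta,s^{1/2}+\la/s)$. By \eqref{gibbs} and \eqref{poh}, the difference of the masses in $B_s$, as well as the $L^1$ distance on $\{s\le\jap x<2s\}$, is at most $C\delta_s$. By Jensen's inequality on these sets, the other terms differ by at most $C\sum_{s\ \rm dyadic}\delta_s|\log\delta_s|\le C\delta\log^2\delta$.
\end{proof}

By scaling, the lemma also holds on $B_4(\xi)$.

\subsection{Solutions that survive the blowup time}
Assume the hypotheses of Theorem \ref{stab} and suppose, for contradiction, that $T_n\ge T+2T_0$ with $T_0>0$. By Proposition \ref{unif}, the integrals $\iint e^n$ up to the time $T+T_0$ are bounded. In particular, $\int_0^TD<\infty$ for the limit solution.

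We move the simple blowup point and the time $T$ to $(0,0)$, and fix a disc $B_{2r_0}\subset\Omega$ containing no other blowup point. Along a subsequence, $e^n\dd x\dd t$ tends to a finite measure $\mathfrak e$. By \eqref{move}, also $u^n(t)\rightharpoonup\mu_t$ uniformly in $t$, with $\mu_0=\mu$. Define
\begin{align*}
X_0(r)&=\int_{B_r}f+\mathfrak e\big(\overline B_r\times\{0<|t|\le r^2\}\big),\\
X(r)&=r^{7/4}\Big(1+\sup_{r\le\rho\le r_0}\rho^{-7/4}X_0(\rho)\Big).
\end{align*}
Then $X(r)\to0$ as $r\to0$, and $X(\rho r)\le\rho^{7/4}X(r)$ for $\rho\ge1$. We write $X=X(r)$. The symbol $a\lessapprox b$ means that $a=O(X^{-\e}b)$ as $r\to0$, for every $\e>0$.

\begin{proposition}\label{key}
As $r\to0$, we have $\int_{B_r}f\lessapprox X^{5/4}$ and $X_0(r)=o(X)$.
\end{proposition}

In its proof, which ends in Subsection \ref{ss-en}, $(u,v)$ denotes $(u^n,v^n)$ rescaled by $r$, and $f_r$ denotes the rescaled $f$. All estimates hold uniformly for $n\ge n(r)$, where $n(r)$ is as large as needed. Now $g=\tau v_t+g_0$ with $g_0=r^2v$. By \eqref{lin} and $X\ge r^{7/4}$,
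\begin{equation}\label{g0}
\|g_0\|_2\le Cr=o(\sqrt X),\qquad\|g_0\|_4\le Cr^{3/2}\le CX^{3/4}.
\end{equation}
Put $R=|\log X|$, $I=\{X^{10}\le|t|\le15\}$, and
\[
\D_0(t)=X+\int_{B_{20}}e,\qquad\D(t)=X+\int_{B_{4R}}e .
\]
Then $\int_I\D_0\le CX$ and $\int_I\D\lessapprox X$. The dissipation in the whole domain is $o(1)$ for $X^{11}\le|t|\le16$. In the \emph{gap} $|t|<X^{10}$ it is only known to be bounded. By \eqref{move}, for $1$-Lipschitz $\varphi$ supported in $B_{4R}$,
\begin{equation}\label{gap}
\int\varphi u(t)-8\pi\varphi(0)-\int\varphi f_r=\begin{cases}O(X^5),&|t|\le X^{10},\\ o(\sqrt{|t|}),&t\in I.\end{cases}
\end{equation}
For Lipschitz $\psi$, \eqref{move} bounds the derivative of $(\int\psi^2u)^{1/2}$ by $\|\nabla\psi\|_\infty(\int_{{\rm supp}\,\psi}e)^{1/2}$. We apply this to truncations of $|x|$, starting from \eqref{gap}, and then apply \eqref{move} to a cutoff function of $B_R$. This gives, for $|t|\le15$,
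\begin{equation}\label{rough}
\int_{B_{10}}|x|^2u\le CX,\qquad\int_{B_{2R}}|x|^2u+\Big|\int_{B_R}u-8\pi\Big|\lessapprox X .
\end{equation}

\begin{lemma}\label{modul}
There are $C^1$ functions $\la,\xi$ on $I$ such that, with $U=U_{\la,\xi}$,
\begin{gather*}
\|u\un_{B_R}-U\|_1=o(1),\qquad\sqrt u+|\nabla v|\le C/\jap x\ \text{ in }B_R,\\
\la+|\xi|\le C\sqrt X,\qquad|\la'|+|\xi'|\le C\sqrt{\D_0}.
\end{gather*}
At the ends of the gap, $\la+|\xi|\le CX^5$. Moreover, for every bubble $U'$,
\[
\|u\un_{B_4(\xi)}-U\|_1\le C\|u\un_{B_4(\xi)}-U'\|_1 .
\]
\end{lemma}

\begin{proof}
For $t\in I$, let $B_{\la_0}(\xi_0)$ be a smallest disc of mass $4\pi$ centered in $\overline B_1$. By \eqref{gap} and \eqref{rough}, $\la_0^2=o(|t|)$ and $\xi_0=o(1)$. So the dissipation on $[t-\la_0^2,t]$ is $o(1)$. Rescale by $\la_0$ at $(\xi_0,t)$, along any sequence $r\to0$. By \eqref{move}, the weak limit is the same at all times in $[-1,0]$, and at some of these times the defects vanish. The limit is nonzero, and has no atoms by the minimality of $\la_0$. By Lemma \ref{alt} it is $U_{1,0}$, and by Lemma \ref{eps} the convergence is locally uniform. As the mass in $B_{2R}$ is $8\pi+o(1)$, the $L^1$ estimate follows.

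If $s=|x-\xi_0|$ is a large multiple of $\la_0$, the mass in $B_{s/2}(x)$ is small. By \eqref{move}, the mass in $B_{s/4}(x)$ remains below $\e_0$ on $[t-cs^2,t]$. So Lemma \ref{eps} gives the pointwise bound.

Fix $\theta_1,\theta_2,\theta_3\in C_c^\infty(B_1)$ whose pairings with $\partial_\la U,\partial_\xi U$ at $(1,0)$ form an invertible matrix. By the implicit function theorem, the conditions $\int(u-U_{\la,\xi})\,\theta_j((x-\xi)/\la)=0$ determine $(\la,\xi)$ near $(\la_0,\xi_0)$. The dependence on $u\in L^1(B_{2\la_0}(\xi_0))$ is Lipschitz in units of $\la_0$, which gives the last claim. Differentiation of these conditions and \eqref{move} bound $\la'$ and $\xi'$. The bounds on $\la+|\xi|$ follow from \eqref{rough} and \eqref{gap}.
\end{proof}

From now on, $y=x-\xi(t)$ and $Z(t)=\la^2+\int_{B_9}|y|^2u\le CX$.

Next, we control the far field. Let $v_*=-4\log|x|$, and let $\|\cdot\|_{*,\rho}$ be the norm dual to $C_c^2(B_\rho)$. In the original variables, put
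\[
Y(\rho)=\rho^{-2}\int_{-\rho^2}^{\rho^2}\sup_\varphi\int\varphi(x/\rho)\dd(\mu_t-8\pi\delta_0)\dd t,
\]
where $\varphi$ runs over $1$-Lipschitz functions supported in $B_1$. By \eqref{rough}, $Y(r)\le C\sqrt{X(r)}$.

\begin{lemma}\label{far}
For $|t|\le15$ we have $\|\nabla(v-v_*)\|_{*,R}\lessapprox\sqrt X$. If $Y(r)=o(\sqrt X)$, then also $\|\nabla(v-v_*)\|_{*,4}=o(\sqrt X)$.
\end{lemma}

\begin{proof}
We work in the original variables. The function $G=8\pi(1-\Delta)^{-1}\delta_0$ differs from $v_*$ by a Lipschitz function near $0$. Let $\varphi=\rho^{-2}(\nabla\vartheta)(x/\rho)$, with $\vartheta$ in the unit ball of $C_c^2(B_1)$. Comparison with the heat flow on $\R^2$ shows that
\[
|\nabla^i{\rm e}^{s(\Delta-1)}\varphi(x)|\le C\rho\,(\rho+\sqrt s+|x|)^{-3-i},\qquad i=0,1 .
\]
Formula \eqref{duh} represents $v^n-G$ with the source $u^n-8\pi\delta_0$. We test it with $\varphi$, and split the kernel dyadically in $\rho+\sqrt s+|x|$. This gives, uniformly in $\vartheta$ and $|t|\le\rho^2$,
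\[
\limsup_{n\to\infty}\Big|\int(v^n(t)-v_*)\varphi\Big|\le C\rho+C\sum_{j\ge0,\ 2^j\rho\le r_0}2^{-j}Y(2^j\rho).
\]
Since $\sqrt{X(2^j\rho)}\le2^{7j/8}\sqrt{X(\rho)}$, the choices $\rho=Rr$ and $\rho=4r$ prove the two claims.
\end{proof}

Let $V=E*(u\un_{B_R})$ and $h=v-V$. By \eqref{rough}, $\|\nabla(V-v_*)\|_{*,R}\lessapprox\sqrt X$. Lemma \ref{far} and interior estimates for $\Delta h=g$ give, for $t\in I$ and each $p<\infty$,
\begin{equation}\label{hp}
\|\nabla h\|_{L^p(B_{R/2})}\lessapprox\sqrt\D .
\end{equation}
If $|\varphi|\le C\jap x^{-2}$ and $1\le q\le2$, then H\"older's inequality yields
\begin{equation}\label{hold}
\|\jap x\varphi\|_q\le C\|\varphi\|_1^{1/2}\|\jap x^2\varphi\|_1^{1/q-1/2}.
\end{equation}
We apply Lemma \ref{near}(i) on $B_4(\xi)$. There $J=u(\nabla w+\nabla h+b)$, where $b$ is the field of the mass in $B_R\setminus B_4(\xi)$. That mass is $\lessapprox X$ and has a bounded density, so $|b|\lessapprox\sqrt X$. Using \eqref{hp}, \eqref{hold} with $q$ close to $1$, and Lemma \ref{modul}, we obtain for $a\in\{1,\frac54\}$
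\begin{equation}\label{delta}
Z(t)\lessapprox X^a\quad\Longrightarrow\quad\|u\un_{B_4(\xi)}-U\|_1\lessapprox\sqrt{X^a\D}.
\end{equation}
In particular, $\delta(t):=\|u\un_{B_R}-U\|_1\lessapprox\sqrt{X\D}$ for all $t\in I$.

\subsection{A local moment with memory}
For $t_*\in[10,13]$ and $t\le t_*$, let
\[
\sigma=t_*+X^{1/4}-t,\qquad\Gamma=\sigma\exp(-|y|^2/4\sigma).
\]
We cut $\Gamma$ off smoothly between the radii $R/4$ and $R/2$. The resulting errors are smaller than any power of $X$, and we omit them.

\begin{lemma}\label{mom}
There are a number $c_*=8\pi+o(1)$ and a function $\beta$ on $I$, both independent of $t_*$, such that the corrected moment
\[
\mathcal W(t)=\int\Gamma u-8\pi\sigma-\frac\tau2\big(c_*\la^2-\beta\big)
\]
satisfies, for $t\in I$, $t\le t_*$,
\[
|\mathcal W'-\Theta|\lessapprox X^{1/4}\D\qquad\text{with some}\quad0\le\Theta\le C\la^2/\sigma .
\]
Moreover, $|\beta|\lessapprox X^{1/2}\D$ on $I$, and $|\beta|\le X^4$ at the ends of the gap.
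\end{lemma}

\begin{proof}
We call a term negligible if it is $\lessapprox X^{1/4}\D$. Recall that $\D\ge X$ and $\sigma\ge X^{1/4}$. We have
\begin{equation}\label{split}
\frac{\rm d}{{\rm d}t}\int\Gamma u=\int u\,(-\Gamma_\sigma+\Delta\Gamma+\nabla V\cdot\nabla\Gamma)+\int u\,(\nabla h-\xi')\cdot\nabla\Gamma .
\end{equation}

\emph{The first integral.} Write $\Gamma=\sigma-|y|^2/4+P$ and $m=\int_{B_R}u$. The polynomial part contributes
\[
-2m+\frac{m^2}{8\pi}=-8\pi+\frac{(m-8\pi)^2}{8\pi},
\]
and the last term is negligible. A direct computation gives
\[
-P_\sigma+\Delta P=4k(y,0),\qquad0\le k(y,0)=y\cdot\nabla P/|y|^2\le C|y|^2/\sigma,
\]
where $k=k_{\nabla P}$. Since $|\nabla^3P|\le C|y|/\sigma$, the kernel $\tilde k(y,y')=k(y,y')-k(y,0)-k(y',0)$ is bounded by $C|y||y'|/\sigma$. After symmetrization, $P$ contributes
\[
\Big(4-\frac m{2\pi}\Big)\int_{B_R}k(y,0)\,u-\frac1{4\pi}\iint_{B_R\times B_R}\tilde k\,u\,u .
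\]
The first term is $\lessapprox X^2/\sigma$. In the second one, replacing $u\un_{B_R}$ with $U$ costs $\lessapprox X\sqrt\delta/\sigma$, because
\[
\int|y|\,|u\un_{B_R}-U|\lessapprox\sqrt{\delta X},\qquad\int|y|\,(u\un_{B_R}+U)\lessapprox\sqrt X .
\]
Both errors are negligible. The potential of $U$ is $v_U=-2\log(\la^2+|y|^2)$. So what remains is
\[
\Theta=\int U\Big(\nabla v_U+\frac{4y}{|y|^2}\Big)\cdot\nabla P=\int U\,\frac{4\la^2}{\la^2+|y|^2}\,k(y,0)\in[0,C\la^2/\sigma].
\]

\emph{The second integral.} By \eqref{hp} and \eqref{hold}, replacing $u$ with $U$ costs $\lessapprox\sqrt{\delta X\D}$, which is negligible. Then $\xi'$ drops out by symmetry.

Let $\ell=X^{-1/4}$. Choose a smooth radial function $\Xi$ with $\int\Xi=0$, supported in $B_{2\ell}$, equal to $4/(1+|y|^2)$ in $B_\ell$, and with $|\Xi|+\ell|\nabla\Xi|\le C\ell^{-2}\log\ell$ outside $B_\ell$. Put $\Xi_\la=\Xi(y/\la)$. Then $\nabla\Xi_\la=-Uy$ for $|y|<\ell\la$, and therefore
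\[
|2U\nabla\Gamma-\nabla\Xi_\la|\le C\frac{\la^2}{\sigma\jap x}+C\frac{\la^2\log\ell}{|y|^3}\un_{\{|y|>\ell\la\}} .
\]
By \eqref{hp} with large $p$, the integral of the right-hand side against $|\nabla h|$ is $\lessapprox(X/\sigma+\sqrt X/\ell)\sqrt\D$, again negligible. We are left with
\[
\frac12\int\nabla\Xi_\la\cdot\nabla h=-\frac\tau2\int v_t\,\Xi_\la-\frac12\int g_0\,\Xi_\la .
\]
The last term is $O(X^{3/2})$ by \eqref{g0}. Define $\beta=\int(v-v_U)\Xi_\la$ and $c_*=2\int\Xi/(1+|y|^2)$. Since $\Xi$ is radial,
\[
\int v_t\,\Xi_\la=\beta'-c_*(\la^2)'-\int(v-v_U)\,\partial_t\Xi_\la .
\]
Both $\Xi_\la$ and $\partial_t\Xi_\la$ have mean zero, and their $L^2$ norms are at most $C\la$ and $C\sqrt\D$, respectively. On $B'=B_{2\ell\la}(\xi)$, the Sobolev--Poincar\'e inequality and \eqref{hp} give
\[
\inf_c\|v-v_U-c\|_{L^2(B')}\le C\int_{B'}|\nabla(v-v_U)|\le C\ell\la\delta+C\int_{B'}|\nabla h|\lessapprox\sqrt{X\D}.
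\]
So the integral containing $\partial_t\Xi_\la$ is negligible, and $|\beta|\lessapprox X\sqrt\D\le X^{1/2}\D$. Inserting all this in \eqref{split}, we get the formula for $\mathcal W'$. Finally, \eqref{lin} bounds $\int_{B'}|\nabla(v-v_U)|$ by $C\ell\la$. Hence $|\beta|\le C\ell\la^2$, which is at most $X^4$ at the ends of the gap.
\end{proof}

Here we use the survival of the solution. Choose $t_*$ with $\D(t_*)\lessapprox X$. At that time $\Gamma\le\sigma=X^{1/4}$, so \eqref{rough} gives $\mathcal W(t_*)_+\lessapprox X^{5/4}$. At both ends of the gap, \eqref{gap} gives
\[
\mathcal W=\int\sigma(0)\,{\rm e}^{-|x|^2/4\sigma(0)}f_r+O(X^4).
\]
This integral is positive, and $\Theta\ge0$. Integrating $\mathcal W'$ from the gap to $t_*$, we conclude that
\begin{equation}\label{gain}
\int_{B_1}f_r+|\mathcal W(\pm X^{10})|\lessapprox X^{5/4}.
\end{equation}
This is the first assertion of Proposition \ref{key}.

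Take two such times, in $[10,11]$ and $[12,13]$, with the corresponding $\sigma_1<\sigma_2$ and $\mathcal W_1,\mathcal W_2$. Let $I'=I\cap[-9,9]$. For $t\in I'$,
\[
\frac{\mathcal W_2}{\sigma_2}-\frac{\mathcal W_1}{\sigma_1}=\int\big({\rm e}^{-|y|^2/4\sigma_2}-{\rm e}^{-|y|^2/4\sigma_1}\big)u+\frac\tau2\Big(\frac1{\sigma_1}-\frac1{\sigma_2}\Big)(c_*\la^2-\beta)\ge cZ-C|\beta| .
\]
By \eqref{gain} and Lemma \ref{mom}, the left-hand side is at most a constant times the integral of $Z$ between the gap and $t$, plus a term $\lessapprox X^{5/4}$. Gronwall's lemma, in both directions of time, gives
\begin{equation}\label{Z}
Z(t)\lessapprox X^{1/4}\D(t)\quad\text{on }I',\qquad\int_{I'}Z\lessapprox X^{5/4}.
\end{equation}

\subsection{The local energy}\label{ss-en}
We first show that
\begin{equation}\label{pin}
\sup\nolimits_{I'}|\xi|=o(\sqrt X).
\end{equation}
For $\psi_\e$ from \eqref{psi} we have $\int\psi_\e u=8\pi\xi_l+O_\e(\sqrt Z+X^{3/4})$. For a fixed $\eta\in C_c^\infty((-9,9)\setminus\{0\})$, equation \eqref{eqv} gives
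\[
\Big|\iint\eta'\psi_\e u\Big|=\Big|\iint v_t\,(\tau\eta'\psi_\e+\eta\Delta\psi_\e-r^2\eta\psi_\e)\Big|\le C_\eta\|\psi_\e\|_{H^2}\sqrt X .
\]
The functions $\xi/\sqrt X$ are bounded in $H^1(I)$ and tend to zero at the ends of the gap. By the last two formulas and \eqref{Z}, their limits as $r\to0$ have zero derivative. This proves \eqref{pin}. Together with \eqref{Z} and \eqref{rough}, it gives $Y(r)=o(\sqrt X)$. So the second part of Lemma \ref{far} applies.

We now redefine $V=E*(u\un_{B_4(\xi)})$ and $h=v-V$, and put $p=V-v_*$, $\mathcal A=B_3\setminus B_2$. Then
\[
\|\nabla p\|_{*,4}+\|p\|_{H^1(\mathcal A)}\le C\big(|\xi|+\sqrt Z+X^{3/4}\big).
\]
Interior estimates and interpolation give, for each $\e>0$,
\[
\|\nabla h\|_{L^2(B_3)}\le\e\sqrt{\D_0}+C_\e\|\nabla h\|_{*,4}.
\]
Since $\int_I\D_0\le CX$, we obtain
\begin{equation}\label{ho}
\int_{I'}\big(\|\nabla h\|_{L^2(B_3)}^2+\|p\|_{H^1(\mathcal A)}^2\big)\dd t=o(X).
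\end{equation}

Subtract a constant from $v$, keeping $g_0$ unchanged, so that $v(0)$ has mean zero on $B_4$. By \eqref{lin} and the bound on the dissipation, $\|v\|_{L^2(B_4)}\le C$ for $|t|\le9$. By \eqref{rough} and Lemma \ref{eps}, $u$, $v$ and $\nabla v$ are bounded on $\mathcal A$ for all these $t$. Let $\chi\ge0$ be a smooth radial function, equal to $1$ on $B_2$ and supported in $B_3$. The local energy
\[
F_\chi=\int\chi\big(u(w-1)+\tfrac12|\nabla v|^2\big)+\int(v-v_*)\nabla\chi\cdot\nabla v_*
\]
satisfies
\begin{equation}\label{loc}
F_\chi'=-\int\chi e-\int\chi v_tg_0-\int\nabla\chi\cdot\big(uw\nabla w+v_t\nabla(v-v_*)\big).
\end{equation}
On $\mathcal A$ we have $uw^2\le C_\e u^{1-\e}$, so $\iint_{\mathcal A\times I'}uw^2\lessapprox X^{5/4}$ by \eqref{Z}. By \eqref{g0}, \eqref{ho} and the Cauchy--Schwarz inequality, the last two terms of \eqref{loc} are $o(X)$ in $L^1(I')$. In the gap they contribute $O(X^5)$.

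Choose $t_\pm\in\pm[2,3]$ at which $\D\lessapprox X$ and the integrand of \eqref{ho} is $o(X)$. At these times $Z\lessapprox X^{5/4}$, so \eqref{delta} gives
\begin{equation}\label{fine}
\|u\un_{B_4(\xi)}-U\|_1\lessapprox X^{9/8}.
\end{equation}
Substituting $v=V+h$ and integrating by parts, we find
\begin{align*}
F_\chi={}&\int\chi u\big(\log u-1-\tfrac12V\big)-\frac12\int v_*\nabla\chi\cdot\nabla v_*+\frac12\int\nabla\chi\cdot(p\nabla v_*-v_*\nabla p)\\
&-\int h\,\nabla\chi\cdot\nabla p-\frac12\int p\,\nabla\chi\cdot\nabla p+\frac12\int\chi|\nabla h|^2 .
\end{align*}
The last two terms are $o(X)$. With the same error, we may replace $h$ in the fourth term by its mean over $B_3$, which is bounded. The third and fourth terms are then linear in $p$, with radial coefficients. By \eqref{fine}, $p=4\log(|x|/|x-\xi|)+o(X)$ in $W^{1,1}(\mathcal A)$, and this logarithm has zero circular means. So these terms are $o(X)$, too.

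The assumption of Lemma \ref{near}(ii) holds at $t_\pm$, by \eqref{hp} with the exponent $4$ and $\|\jap xu\|_{L^{4/3}(B_s(\xi))}\le Cs^{1/2}$. Thus, by \eqref{fine} and $Z\lessapprox X^{5/4}$, the first term equals $\F_*-8\pi+o(X)$. We have shown that $F_\chi(t_-)-F_\chi(t_+)=o(X)$. By \eqref{loc},
\[
\int_{-2}^2\int_{B_2}e=o(X).
\]
Letting $n\to\infty$ and using \eqref{gain}, we get $X_0(r)=o(X)$. Proposition \ref{key} is proved.

\subsection{Proofs of the stability results}

\begin{proof}[Proof of Theorem \ref{stab}]
By Proposition \ref{key}, $X_0(\rho)\le X(\rho)/2$ for small $\rho$. The function $r^{-7/4}X(r)$ is nonincreasing. So its definition gives $r^{-7/4}X(r)\le C+\frac12r^{-7/4}X(r)$, that is, $X(r)\le Cr^{7/4}$. Using Proposition \ref{key} again, we get
\[
\int_{B_r}f\le C_\e r^{35/16-\e}\qquad\text{for every }\e>0 .
\]
Since $35/16>2$ and $\int_0^TD<\infty$, this contradicts Lemma \ref{pos}(ii). Hence $\limsup T_n\le T$. The inequality $\liminf T_n\ge T$ follows from continuous dependence. Finally, \eqref{mod} is uniform in $n$, and $u^n(t)\to u(t)$ for $t<T$. So $\mu_n\rightharpoonup\mu$.
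\end{proof}

\begin{proof}[Proof of Corollary \ref{open}]
Let $S=\{x_0\}$ be simple. The atoms of $\mu_n$ have mass at least $\e_0$, so they tend to $x_0$. Their total mass is at most $8\pi+o(1)$. By Proposition \ref{quant}, there is exactly one, and it is simple. For a radial solution in a disc, $S$ is finite, so it is the center. Proposition \ref{quant} with $N>M/8\pi$ shows that this point is simple.
\end{proof}

\section{Blowup with $8\pi N$ concentration of mass}\label{s5}

Put $x_*=0$ and $\omega=\Omega$ in case (i) of Theorem \ref{coll}. In case (ii), put $N=2$ and take $x_*\in\omega$. Fix $\varrho>0$ with $\overline B_{5\varrho}(x_*)\subset\omega$, a number $m_0\in(8\pi,M/N)$, and a smooth radial probability density $\eta$ supported in $B_1$. For $p_i\in\overline B_{2\varrho}(x_*)$ and $0<\e_i\le\varrho$, consider the data
\begin{equation}\label{data}
u_0=\frac{M-Nm_0}{|\Omega|}+m_0\sum_{i=1}^N\e_i^{-2}\eta\Big(\frac{x-p_i}{\e_i}\Big),\qquad v_0=(1-\Delta)^{-1}u_0 .
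\end{equation}
The Green function of $1-\Delta$ is positive, and it is at least $E(x-y)-C$ on $\overline B_{3\varrho}(x_*)^2$. Hence
\[
F(0)=\int u_0\log u_0-\frac12\int u_0v_0\le C-\frac{m_0(m_0-8\pi)}{4\pi}\sum_i\log\frac\varrho{\e_i}.
\]
So all these data satisfy \eqref{class} with one $K$. Let $\e=\min\e_i\to0$. By Proposition \ref{unif} and \eqref{mod}, uniformly in the other parameters,
\begin{equation}\label{quick}
T\to0,\qquad\sup_{\|\nabla\varphi\|_\infty\le1}\Big|\int\varphi\dd\mu-\int\varphi u_0\Big|\to0 .
\end{equation}
We fix a small $\e$. Since atoms have mass at least $\e_0$, it follows that $\emptyset\ne S\subset B_{4\varrho}(x_*)$. In particular, Proposition \ref{quant} applies at every blowup point.

\begin{proof}[Proof of Theorem \ref{coll}(i)]
Take $\e_j=\e$ and $p_j=2\varrho\,\theta\,{\rm e}^{2\pi{\rm i}j/N}$, with $0\le\theta\le1$. The solutions are $N$-symmetric, and $M<8\pi(N+1)$. By Proposition \ref{quant}, exactly one of the following holds:
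\begin{itemize}
\item[(a)] $S=\{0\}$ and $m(0)=8\pi$;
\item[(b)] $S$ consists of $N$ simple points, and $0\notin S$;
\item[(c)] $S=\{0\}$ and $m(0)=8\pi N$.
\end{itemize}
The set of $\theta$ with (a) is open by Corollary \ref{open}, and it contains $\theta=0$, where the data are radial. Case (b) is equivalent to $\mu(\{0\})=0$. It is an open condition by Theorem \ref{stab}, because an atom at $0$ of mass at least $8\pi$ persists under weak limits. By \eqref{quick}, (b) holds for $\theta=1$. As $[0,1]$ is connected, (c) holds for some $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coll}(ii)]
The data \eqref{data} depend only on the unordered pair $\{(p_1,\e_1),(p_2,\e_2)\}$. We form a loop of such pairs from two arcs. On the first arc, $p_1=x_*-(2\varrho,0)$ and $p_2=x_*+(2\varrho,0)$, while $(\e_1,\e_2)$ runs along the segments from $(\e,\varrho)$ to $(\e,\e)$ and then to $(\varrho,\e)$. On the second arc, $(\e_1,\e_2)=(\varrho,\e)$, and both points rotate by $\pi$ about $x_*$. Moving both $(p_i,\e_i)$ linearly to $(x_*,\e)$ contracts the loop and keeps $\min\e_i=\e$. We obtain a continuous family of data, parametrized by $\theta$ in a closed disc.

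Let $B^\pm=\overline B_{3\varrho/2}(x_*\pm(2\varrho,0))$. We use \eqref{quick}, Proposition \ref{quant} and $M-m_0<16\pi$. On the first arc, $S(\theta)\subset B^-\cup B^+$, with at most one point in each disc. On the second arc, $S(\theta)$ is one point, close to $p_2$. In particular, $S(\theta)\subset B^-$ at the beginning of the first arc, and $S(\theta)\subset B^+$ at its end.

Since $M<24\pi$, it suffices to find an atom of mass $16\pi$. Suppose that there is none. Then each $S(\theta)$ consists of one or two simple points. By Theorem \ref{stab}, $\mu$ is weakly continuous in $\theta$, so $S(\theta)$ has a closed graph. When $S(\theta)$ has two points, their distance is at least $5\delta$ for some fixed $\delta\in(0,\varrho/5)$; otherwise a limit would have an atom of mass $16\pi$.

Each $\theta$ has a neighborhood in which $S$ lies within $\delta$ of $S(\theta)$. Triangulate the parameter disc so finely that every triangle lies in such a neighborhood, with the ends of the arcs among the vertices. Choose one blowup point at each vertex. Call an edge \emph{long} if the points chosen at its ends are more than $2\delta$ apart. The three points of a triangle lie in at most two discs of radius $\delta$, whose distance is at least $3\delta$. So each triangle has zero or two long edges. Consequently, the number of long boundary edges is even.

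On the other hand, let the mesh be fine enough. By the closed graph property, the second arc has no long edges, and an edge of the first arc is long exactly when its points lie in different discs $B^\pm$. Along the first arc the chosen point passes from $B^-$ to $B^+$. So the number of long boundary edges is odd, a contradiction.
\end{proof}

\end{document}
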